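\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\rank}{{\rm rank}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\ra}{\rightarrow}
\def\Om{\Omega}
\def\Lam{\Lambda}
\def\lra{\longrightarrow}
\def\oq{\overline{q}}
\def\me{\medskip}
\def\noi{\noindent}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\title[A superlinear Castelnuovo--de Franchis inequality]{A superlinear Castelnuovo--de Franchis inequality for quasi-projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Castelnuovo--de Franchis inequality bounds the rank of the cup product on the first cohomology of a variety from below by a linear function of the codimension $s$ of the classes coming from curves. We show that linear growth is never the true order: on every smooth complex quasi-projective variety the rank is at least a constant times $s\log^2 s$. In particular, the number of relations of a non-fibered quasi-projective group is superlinear in its first Betti number. The main step concerns the kernel of a matrix with one positive eigenvalue. It also bounds by $O(n/\log^2n)$ the multiplicity of the second eigenvalue of a connected graph of bounded degree on $n$ vertices.
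\end{abstract}

\maketitle

\section{Introduction}

Two independent holomorphic $1$-forms on a projective variety have zero wedge product only when they come from a curve. This theorem of Castelnuovo and de Franchis holds also for logarithmic forms, by Bauer \cite{Ba}, and it is a basic restriction on the fundamental groups of algebraic varieties, see \cite{ABCKT, Ca}. A dimension count turns it into the inequality $p_g\ge 2q-3$ for surfaces without pencils of genus at least two. Refinements and generalizations are found in \cite{ABCKT}, Causin-Pirola \cite{CP}, Lazarsfeld-Popa \cite{LP}, and Gonz\'alez-Alonso \cite{GA}. Recently, Du-Ling \cite{DL} excluded equality for $q\ge 6$, and Pardini-Tirabassi \cite{PT} proved that the logarithmic geometric genus and irregularity of an open surface of maximal Albanese dimension satisfy $\overline{P}_1\ge\oq-1$. For surfaces, and hence for fundamental groups, all these bounds are linear in the irregularity. They leave open whether linear growth can actually occur in the absence of large pencils. We show that it cannot, for any smooth quasi-projective variety, see Theorem \ref{thmMain}.

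\me
Let $U$ be a connected smooth complex quasi-projective variety. Write $U=X-D$, with $X$ smooth projective and $D$ a simple normal crossings divisor. Set
\begin{align*}
\oq(U)&:=\dim H^0(X,\Om^1_X(\log D)),\\
w(U)&:=\rank\big(\Lam^2H^0(X,\Om^1_X(\log D))\lra H^0(X,\Om^2_X(\log D))\big).
\end{align*}
A {\it pencil} on $U$ is a dominant morphism $U\ra C$ to a smooth curve, with connected general fiber. Let $\gamma(U)$ be the maximum of $\oq(C)$ over all pencils, or $0$ if there are none, and let
$$
s(U):=\oq(U)-\gamma(U).
$$
When $\gamma(U)\ge 2$, this is the codimension of the first resonance variety of the algebra of logarithmic forms. The classical dimension count gives $w(U)\ge 2s(U)-3$. All logarithms below are natural.

\begin{thm}\label{thmMain}
If $s=s(U)\ge 3$, then
$$
w(U)\ge \frac{s}{60}\,\log^2\frac{s}{3}.
$$
In particular, if $U$ is a surface, this is a lower bound for $\overline{P}_1(U)=\dim H^0(X,K_X+D)$.
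\end{thm}

A group $G$ is {\it quasi-projective} if it is isomorphic to some $\pi_1(U)$. Define $\sigma(G)$ to be the minimum of $b_1(G)-b_1(Q)$ over the quotients $Q$ of $G$ that are free groups or fundamental groups of compact Riemann surfaces. If $G$ is {\it non-fibered}, that is, if all such quotients are abelian, then $\sigma(G)\ge b_1(G)-2$.

\begin{cor}\label{corGroups} Let $G$ be a quasi-projective group.

\noi (a) If $\sigma=\sigma(G)\ge 6$, then $b_2(G)\ge \frac{\sigma}{120}\log^2\frac{\sigma}{6}$. Every presentation of $G$ has at least this many relations.

\noi (b) The subgroups $G'\subset G$ of finite index $N\ge 2$, normal or not, satisfy $\sigma(G')=O(N/\log^2N)$, with a constant depending only on $G$.
\end{cor}

For complements of plane curves the method gives an incidence bound that does not involve degrees or genera.

\begin{cor}\label{corCurves}
Let $C\subset\bP^2$ be a reduced curve with $k$ irreducible components, and let $r_x$ be the number of its branches at $x$. Assume that no linear pencil of plane curves without fixed components has more than $p$ members supported on $C$, where $1\le p<k$. Then
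$$
\sum_{x\in C}(r_x-1)\ge k-1+\frac{(k-p)\log^2(k-p)}{20}.
$$
\end{cor}

The difficulty in Theorem \ref{thmMain} comes from the forms with poles, since their products need not be square integrable. We handle them through the intersection matrix of $D$. Call a real symmetric matrix $M$ {\it admissible} if:
\begin{itemize}
\item $M_{ij}\ge 0$ for $i\ne j$;
\item the graph whose edges are the pairs $i\neq j$ with $M_{ij}>0$ is connected;
\item $M$ has exactly one positive eigenvalue, counted with multiplicity.
\end{itemize}
Up to sign, these are the matrices of Colin de Verdi\`ere \cite{CdV}, without his transversality condition. For a subspace $L\subset\ker M$, let $\rho(L)$ be the rank of the map
\begin{equation}\label{eqWr}
\Lam^2L\lra \bR^{\{\text{edges}\}},\qquad a\wedge b\mapsto (a_ib_j-a_jb_i)_{i<j,\ M_{ij}>0}.
\end{equation}
A two-dimensional subspace $P\subset\ker M$ is an {\it isotropic plane} if $\rho(P)=0$.

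\begin{thm}\label{thmMatrix}
Let $M$ be admissible, and let $L\subset\ker M$ be a subspace of dimension $m\ge 1$ containing no isotropic plane. Then
$$
\rho(L)\ge \frac{m\log^2m}{20}.
$$
\end{thm}

This has a consequence outside algebraic geometry. For connected graphs of bounded degree on $n$ vertices, Jiang-Tidor-Yao-Zhang-Zhao \cite{JTYZZ} showed that the second largest adjacency eigenvalue has multiplicity $O(n/\log\log n)$. For the normalized adjacency matrix, McKenzie-Rasmussen-Srivastava \cite{MRS} obtained $n/(\log n)^{1/5-o(1)}$. The next bound covers both matrices, and arbitrary edge weights and potentials.

\begin{cor}\label{corGraphs}
Consider a connected graph with $n\ge 2$ vertices, $N$ edges, and maximum degree $\Delta$. Let $A$ be a real symmetric matrix with arbitrary diagonal, whose off-diagonal entries are positive on the edges and zero elsewhere. If the second largest eigenvalue of $A$ has multiplicity $\kappa\ge\Delta$, then
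$$
(\kappa-\Delta+1)\log^2(\kappa-\Delta+1)\le 20N.
$$
Hence the multiplicity is always $O(\Delta n/\log^2n)$, with an absolute constant.
\end{cor}

Several known techniques enter the proofs. We pass to a subspace transversal to the resonance locus, as in \cite{LP} and Budur \cite{Bu}. The kernel of $M$ gives a balanced configuration of vectors, as in Lov\'asz-Schrijver \cite{LS} and, for intersection matrices, Babaee-Huh \cite{BH}. We read the signature of $M$ as a Poincar\'e inequality on a union of spherical arcs; Shenfeld-van Handel \cite{SvH} do this for mixed volumes. Rescaling to an isotropic position goes back to Barthe \cite{Bar} and Forster \cite{Fo}, and rescaling followed by a trace estimate of the rank is used in \cite{BDWY}. The factor $\log^2m$ comes from the classical logarithmic cutoff. That step can be seen as a finite, quantitative analog of Gromov's truncation argument for $L^2$ forms \cite{Gr}.

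\me
Section 2 collects the facts we quote and three lemmas of linear algebra. The results stated above are proved in Section 3. Section 4 discusses how far they may be from optimal; we do not determine the exact order of growth.

\section{Preliminaries}

\subsection{Logarithmic forms.}\label{subsLog} Let $U=X-D$ be as above, with $n=\dim X\ge 2$, and let $D_1,\ldots,D_l$ be the components of $D$. Define
$$
K:=\Big\{a\in\bR^l\ \Big|\ \sum a_i[D_i]=0\text{ in }H^2(X,\bR)\Big\},
$$
and put $g=\dim H^0(X,\Om^1_X)$ and $t=\dim K$. Taking residues gives an exact sequence
$$
0\lra H^0(X,\Om^1_X)\lra H^0(X,\Om^1_X(\log D))\lra K\otimes\bC\lra 0 .
$$
By Deligne \cite{De}, logarithmic forms are closed and inject into $H^\bullet(U,\bC)$. Moreover
$$
\oq(U)=g+t,\qquad b_1(U)=2g+t,
$$
and $t$ is the dimension of the weight two quotient of $H^1(U)$. These formulas hold for curves too.

\me
Fix a smooth very ample divisor $D_0$ that is not a component of $D$. By the Hodge index theorem, the form $(\alpha,\beta)\mapsto\alpha\cdot\beta\cdot D_0^{n-2}$ on real $(1,1)$-classes is nondegenerate and has exactly one positive eigenvalue. Let
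\begin{equation}\label{eqM}
M_{ij}:=D_i\cdot D_j\cdot D_0^{n-2},\qquad 0\le i,j\le l.
\end{equation}
For $i\ne j$, this number is positive if $D_i$ meets $D_j$, and zero otherwise. Since $D_0$ meets every $D_i$ and $M_{00}>0$, the matrix $M$ is admissible. Setting $a_0=0$, we regard $K$ as a subspace of $\ker M$.

If two logarithmic forms have residues $a,b\in K$, then their product has double residue $a_ib_j-a_jb_i$ along $D_i\cap D_j$, for $1\le i<j\le l$. The edges at the vertex $0$ contribute nothing to (\ref{eqWr}). Therefore
\begin{equation}\label{eqRes}
w(U)\ge\rho(L)\quad\text{for every subspace } L\subset K.
\end{equation}

\subsection{Fibrations.} A {\it fibration} is a surjective morphism $f:X\ra B$ with connected fibers onto a smooth projective curve. We use the following two results.

\begin{thm}\label{thmCdF}{\bf (Castelnuovo-de Franchis, see \cite{ABCKT})} If $a,b\in H^0(X,\Om^1_X)$ are linearly independent and $a\wedge b=0$, then $a,b\in f^*H^0(B,\Om_B^1)$ for some fibration $f:X\ra B$.
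\end{thm}

\begin{thm}\label{thmTo}{\bf (Totaro \cite{To})} Let $Z_1,\ldots,Z_r$, with $r\ge 3$, be nonzero, connected, pairwise disjoint effective divisors on $X$, whose classes lie on a line in $H^2(X,\bQ)$. Then there is a fibration of $X$ such that each $Z_i$ is a positive rational multiple of a fiber.
\end{thm}

For a fibration $f$, let $\Sigma_f\subset B$ be the set of points whose fibers are contained in $D$. Let $K_f\subset K$ consist of the pullbacks of the real divisors of degree zero supported on $\Sigma_f$. Then $U\ra B-\Sigma_f$ is a pencil, so
\begin{equation}\label{eqGamma}
{\rm genus}(B)+\dim K_f=\oq(B-\Sigma_f)\le\gamma(U).
\end{equation}
There are only countably many subspaces $K_f$, because they are defined over $\bQ$. The subspaces $f^*H^0(B,\Om^1_B)$ are also countable in number, since each is determined by $f^*H^1(B,\bQ)$.

\subsection{Linear algebra.} Let $V$ be a real or complex vector space of dimension $m$.

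\begin{lem}\label{lemTrans}
Given countably many subspaces of $V$ of dimension at most $h\le m$, there is a subspace of dimension $m-h$ meeting each of them only in $0$.
\end{lem}
\begin{proof}
Each given subspace excludes a subset of measure zero of the Grassmannian.
\end{proof}

An inner product on $V$ induces inner products on $V^*$ and $\Lam^2V$. Determinants of inner products are taken with respect to a fixed one.

\begin{lem}\label{lemMin}
Let $m\ge3$ and $p>0$. Let $\Psi$ be a positive continuous function on pairs of independent elements of $V^*$, with $\Psi(\alpha a,\beta b)=(\alpha\beta)^p\Psi(a,b)$ for $\alpha,\beta>0$. Let $\Phi$ be a continuous function of the inner product on $V$, such that $\Phi\ge\Psi(a,b)$ whenever $a,b$ are orthonormal for that inner product. Then $\Phi$ attains a minimum on the inner products of determinant $1$.
\end{lem}
\begin{proof}
By compactness, $\Psi\ge c>0$ on the pairs that are orthonormal for the fixed inner product. Take another inner product, of determinant $1$. There is a basis $e_1,\ldots,e_m$ that is orthonormal for the fixed one and orthogonal for the new one, with new lengths $\lambda_1\ge\ldots\ge\lambda_m$ of product $1$. Then $\lambda_2^{m-1}\ge 1/\lambda_1$, and so
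$$
\Phi\ge\Psi(\lambda_1e_1^*,\lambda_2e_2^*)\ge c(\lambda_1\lambda_2)^p\ge c\lambda_1^{p(m-2)/(m-1)}.
$$
Hence $\lambda_1$ is bounded on each sublevel set of $\Phi$, and these sets are compact.
\end{proof}

Now fix an inner product. A unit decomposable bivector $\xi\in\Lam^2V$ determines a plane in $V$. We write $a|_\xi$ for the restriction of $a\in V^*$ to this plane, and $P_\xi$ for the orthogonal projection onto it. A probability measure $\mu$ on such bivectors is {\it balanced} if
\begin{equation}\label{eqBal}
\int\|a|_\xi\|^2\,d\mu=\frac{2}{m}\|a\|^2\quad\text{for all }a\in V^*.
\end{equation}
This holds as soon as $\int\tr(BP_\xi)\,d\mu=0$ for all traceless self-adjoint operators $B$. Indeed, $\int P_\xi\, d\mu$ is then a scalar operator of trace $2$.

\begin{lem}\label{lemRank}
Let $\mu$ be a probability measure on the unit decomposable bivectors of a subspace $R\subset\Lam^2V$. If $\int|\xi(a,b)|^2d\mu\le\epsilon$ for all orthonormal $a,b\in V^*$, then $\dim R\ge1/\epsilon$.
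\end{lem}
\begin{proof}
The self-adjoint operator $T=\int\xi\xi^*d\mu$ on $\Lam^2V$ has image in $R$ and trace $1$. Pairing with a unit decomposable bivector $\eta$ is evaluation on an orthonormal pair. So $\tr T^2=\iint|\langle\xi,\eta\rangle|^2d\mu(\xi)d\mu(\eta)\le\epsilon$. Now use $(\tr T)^2\le\rank T\cdot\tr T^2$.
\end{proof}

\section{Proofs}

\subsection{The arcs attached to a kernel.}\label{subsArcs} Let $M$ be admissible. Let $L\subset\ker M$ have dimension $m\ge2$ and contain no isotropic plane. Put $V=L^*$, and define $v_i\in V$ by $v_i(a)=a_i$. Then
\begin{equation}\label{eqKer}
\sum_jM_{ij}v_j=0\quad\text{for all }i.
\end{equation}
An edge $ij$ is {\it active} if $v_i$ and $v_j$ are independent. The bivectors $v_i\wedge v_j$ of the active edges span a space of dimension $\rho(L)>0$.

\me
Choose an inner product on $V$. For $v_i\ne0$ put $u_i=v_i/|v_i|$, and let $\theta_{ij}\in[0,\pi]$ be the angle between $u_i$ and $u_j$. To an active edge we attach the shortest arc from $u_i$ to $u_j$ on the unit sphere, parametrized by arclength, with weight
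$$
c_{ij}:=M_{ij}|v_i\wedge v_j|=M_{ij}|v_i||v_j|\sin\theta_{ij}.
$$
Its unit tangent at $u_i$, pointing into the arc, is $\tau_{ij}=(u_j-\cos\theta_{ij}\,u_i)/\sin\theta_{ij}$. Projecting (\ref{eqKer}) onto $u_i^\perp$ gives
\begin{equation}\label{eqStat}
\sum_{j:\ ij\text{ active}}c_{ij}\tau_{ij}=0 .
\end{equation}
Let
$$
\Phi:=\sum_{ij\text{ active}}c_{ij}\theta_{ij},
$$
each edge being counted once. Let $\mu$ be the probability measure on the disjoint union of the arcs that equals $c_{ij}/\Phi$ times arclength on the arc $ij$. A prime will denote the derivative along the arcs. We view an element $a\in L$ as a linear function on $V$, so that $a''=-a$.

\begin{lem}\label{lemPoinc}
For every real Lipschitz function $f$ on the unit sphere and every $a\in L$,
\begin{align}
\int af\,d\mu&=\int a'f'\,d\mu,\label{eqParts}\\
\int (f^2-f'^2)\,d\mu&\le\Big(\int f\,d\mu\Big)^2.\label{eqPoinc}
\end{align}
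\end{lem}
\begin{proof}
Write $f_i=f(u_i)$. Since $a''=-a$, the integral of $af-a'f'$ over the arc $ij$ is $a(\tau_{ij})f_i+a(\tau_{ji})f_j$. So (\ref{eqParts}) follows from (\ref{eqStat}).

Denote by $Q(f)$ the left side of (\ref{eqPoinc}). Define a vector $x$, linearly in $f$, by $x_i=|v_i|f_i$ if $v_i\neq 0$, and $x_i=0$ otherwise. We claim that
\begin{equation}\label{eqComp}
\Phi\cdot Q(f)\le x^tMx .
\end{equation}
By (\ref{eqKer}) we have $M_{ii}|v_i|^2=-\sum_{j\ne i}M_{ij}\langle v_i,v_j\rangle$. Hence
$$
x^tMx=\sum M_{ij}|v_i||v_j|\big(2f_if_j-\cos\theta_{ij}\,(f_i^2+f_j^2)\big),
$$
summed over the edges with $v_i,v_j\ne0$. A term with $\theta_{ij}=0$ vanishes, since then $f_i=f_j$. A term with $\theta_{ij}=\pi$ is nonnegative.

On an active arc, of length $\theta<\pi$, write $f=h+k$ with
$$
h(y)=\frac{f_i\sin(\theta-y)+f_j\sin y}{\sin\theta},\qquad 0\le y\le \theta.
$$
Then $h''=-h$, and $k$ vanishes at both ends. So $\int(hk-h'k')=0$, and $\int(k^2-k'^2)\le0$ by Wirtinger's inequality. Thus
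$$
\int_0^\theta(f^2-f'^2)\le\int_0^\theta(h^2-h'^2)=\frac{2f_if_j-\cos\theta\,(f_i^2+f_j^2)}{\sin\theta}.
$$
Multiplying by $c_{ij}$ and summing proves (\ref{eqComp}).

Since $M$ has one positive eigenvalue, (\ref{eqComp}) shows that $Q$ is not positive definite on any two-dimensional space of functions. Now $Q(1)=1$, and $f_0=f-\int f\,d\mu$ is $Q$-orthogonal to $1$. Therefore $Q(f_0)\le0$, which is (\ref{eqPoinc}).
\end{proof}

If $u$ is the position vector, then $\xi=u\wedge u'$ is a unit decomposable bivector. It is constant on the arc $ij$, where it is proportional to $v_i\wedge v_j$. In this way $\mu$ induces a measure on bivectors. For orthonormal $a,b\in L$, put
$$
z:=a+\sqrt{-1}\,b,\qquad r:=|z|,\qquad W:=ab'-ba'=\xi(a,b).
$$
On the arcs we have $r\le1$ and $|z'|\le1$. Where $r>0$, we also have
\begin{equation}\label{eqPolar}
(\arg z)'=\frac{W}{r^2},\qquad |z'|^2=r'^2+\frac{W^2}{r^2}.
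\end{equation}

\subsection{The choice of the inner product.} We now regard $\Phi$ as a function of the inner product. It is smooth, since the set of active edges does not depend on the inner product.

\begin{prop}\label{propBal}
If $m\ge3$, there is an inner product on $V$ for which $\mu$ is balanced.
\end{prop}
\begin{proof}
Vary the inner product in the direction $\langle B\,\cdot,\cdot\rangle$, with $B$ self-adjoint. On the arc $ij$, differentiating $|v_i\wedge v_j|$ and $\cos\theta_{ij}=\langle v_i,v_j\rangle/(|v_i||v_j|)$ gives
$$
\dot c_{ij}=\tfrac12c_{ij}\,\tr(BP_\xi),\qquad
\dot\theta_{ij}=-\tfrac12\big(\langle Bu_i,\tau_{ij}\rangle+\langle Bu_j,\tau_{ji}\rangle\big).
$$
By (\ref{eqStat}), $\sum c_{ij}\dot\theta_{ij}=0$. Hence
\begin{equation}\label{eqVar}
\dot\Phi=\frac{\Phi}{2}\int\tr(BP_\xi)\,d\mu .
\end{equation}
So it suffices to show that $\Phi$ has a minimum on the inner products of determinant $1$. We check the hypotheses of Lemma \ref{lemMin} with $p=1$.

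For vectors $v,v^\circ$ of the Euclidean plane $\bR^2$, let $F(v,v^\circ)$ be $|v\wedge v^\circ|$ times the angle between them, and $0$ if they are dependent. This function is continuous. For independent $a,b\in L$, set
$$
\Psi(a,b):=\sum_{i<j}M_{ij}\,F\big((a_i,b_i),(a_j,b_j)\big).
$$
It is positive because $L$ contains no isotropic plane.

Note that $\Psi(a,b)$ is the number $\Phi$ attached to the span of $a$ and $b$, for the inner product making $a,b$ orthonormal. In dimension two, (\ref{eqVar}) reads $\dot\Phi=\frac12\Phi\,\tr B$. Thus, in that dimension, $\Phi$ is a constant times the square root of the determinant of the inner product. It follows that $\Psi(\alpha a,\beta b)=\alpha\beta\,\Psi(a,b)$.

Finally, let $a,b\in L$ be orthonormal for a given inner product on $V$. Only the active edges with $W\ne0$ contribute to $\Psi(a,b)$. For such an edge, $M_{ij}|a_ib_j-a_jb_i|=c_{ij}|W|$. By (\ref{eqPolar}), the angle between $(a_i,b_i)$ and $(a_j,b_j)$ is the integral of $|W|/r^2$ over the arc, and $W^2/r^2\le1$. So the contribution of the edge is at most $c_{ij}\theta_{ij}$. Hence $\Psi(a,b)\le\Phi$.
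\end{proof}

\subsection{The estimate for $W$.} The next statement is the source of the logarithmic gain.

\begin{prop}\label{propW}
If $\mu$ is balanced, then for all orthonormal $a,b\in L$,
$$
\int W^2\,d\mu\le\frac{20}{m\log^2m}.
$$
\end{prop}
\begin{proof}
We have $\|a|_\xi\|^2=a^2+a'^2$. By (\ref{eqParts}), $a^2$ and $a'^2$ have the same integral, and similarly for $b$. So (\ref{eqBal}) gives
\begin{equation}\label{eqEnergy}
\int r^2\,d\mu=\int|z'|^2\,d\mu=\frac2m .
\end{equation}

Consider the function $\chi=\max\{0,\log(r\sqrt m)\}$ on the sphere. It is Lipschitz and vanishes where $r\le1/\sqrt m$. Apply (\ref{eqParts}) to $a$ with $f=\chi^2a$, and to $b$ with $f=\chi^2b$. Adding, and using (\ref{eqPolar}), we get
$$
\int\chi^2r^2\,d\mu=\int\Big(\chi^2r'^2+\chi^2\frac{W^2}{r^2}+2\chi\chi'rr'\Big)d\mu .
$$
Equivalently,
$$
\int\chi^2\frac{W^2}{r^2}\,d\mu=\int\chi'^2r^2\,d\mu+\int\big((\chi r)^2-((\chi r)')^2\big)\,d\mu .
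$$
Almost everywhere $|\chi'|r\le|z'|$, so the first term on the right is at most $2/m$. By (\ref{eqPoinc}), the second is at most $(\int\chi r\,d\mu)^2$. Since $\log y\le y/e$, we have $\chi\le r\sqrt m/e$, and (\ref{eqEnergy}) gives $\int\chi r\,d\mu\le2/(e\sqrt m)$. Therefore
\begin{equation}\label{eqKey}
\int\chi^2\frac{W^2}{r^2}\,d\mu\le\frac2m+\frac{4}{e^2m}\le\frac3m .
\end{equation}

The function $y/\log y$ is increasing for $y\ge e$. Hence, where $e/\sqrt m\le r\le1$, we have $r^2\le4\chi^2/\log^2m$. By (\ref{eqKey}), this region contributes at most $12/(m\log^2m)$ to $\int W^2d\mu$.

Where $r<e/\sqrt m$, we have $W^2\le r^2|z'|^2\le e^2|z'|^2/m$. By (\ref{eqEnergy}), this region contributes at most $2e^2/m^2$. This is at most $8/(m\log^2m)$, because $\log^2m\le4m/e^2$.
\end{proof}

\noi{\it Proof of Theorem \ref{thmMatrix}.} For $m=1$ the bound is zero, and for $m=2$ we have $\rho(L)=1$. For $m\ge3$, choose the inner product given by Proposition \ref{propBal}. The bivectors $\xi$ lie in a space of dimension $\rho(L)$. Now apply Proposition \ref{propW} and Lemma \ref{lemRank}. $\quad\Box$

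\subsection{Isotropic planes.} Let $M$ be admissible. By Perron-Frobenius, its positive eigenvalue has a positive eigenvector. This vector is orthogonal to $\ker M$, so $\ker M$ contains no nonzero nonnegative vector. The form induced by $M$ modulo $\ker M$ is Lorentzian.

A {\it fiber vector} is a nonzero nonnegative vector $x$ whose support $S$ is connected and satisfies $(Mx)_i=0$ for all $i\in S$. By Perron-Frobenius again, $x$ spans the kernel of the principal submatrix on $S$. So it is determined by $S$ up to a scalar. The following lemma is in the spirit of van der Holst's lemma on nodal domains \cite{vdH}.

\begin{lem}\label{lemIso}
Every isotropic plane in $\ker M$ lies in the span of fiber vectors $x_1,\ldots,x_r$, with $r\ge3$, whose supports are pairwise disjoint and nonadjacent. The union of these supports is the support of the plane, and the vectors $Mx_1,\ldots, Mx_r$ are proportional.
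\end{lem}
\begin{proof}
Let $a,b$ be a basis of the plane. Let $S_1,\ldots,S_r$ be the connected components of the subgraph on the vertices with $(a_i,b_i)\ne0$. By isotropy, the vectors $(a_i,b_i)$ are all parallel within each $S_\alpha$. So
$$
(a,b)=\sum_\alpha x_\alpha\otimes p_\alpha,
$$
where $x_\alpha$ has support $S_\alpha$ and $0\ne p_\alpha\in\bR^2$. The $p_\alpha$ span $\bR^2$, so $r\ge2$. From $Ma=Mb=0$ we see that $Mx_\alpha$ vanishes on $S_\alpha$. Hence $x_\alpha^tMx_\beta=0$ for all $\alpha,\beta$.

Let $y_\alpha$ be the vector of absolute values of the entries of $x_\alpha$. Then $y_\alpha^tMy_\alpha\ge x_\alpha^tMx_\alpha=0$. Since $S_\alpha$ is connected, the inequality is strict if $x_\alpha$ changes sign. Suppose that this happens, and take $\beta\ne\alpha$. Then $y_\beta$ has nonnegative square and is orthogonal to a vector of positive square. Thus $y_\beta\in\ker M$, which is impossible. So, after changing signs, all the $x_\alpha$ are fiber vectors.

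Orthogonal null vectors of a Lorentzian form are proportional. Therefore $Mx_\alpha=\lambda_\alpha Mx_1\neq 0$, and $\sum\lambda_\alpha p_\alpha=0$. As the $p_\alpha$ span $\bR^2$, this forces $r\ge3$.
\end{proof}

\noi{\it Proof of Corollary \ref{corGraphs}.} The largest eigenvalue of $A$ is simple. So if $\lambda$ is the second largest, then $M=A-\lambda I$ is admissible, and $\dim\ker M=\kappa$.

Let $x$ be a fiber vector with support $S$. The support $T$ of $Mx$ is the nonempty set of vertices outside $S$ that are adjacent to $S$. Thus $S$ is a connected component of the complement of $T$, and every vertex of $T$ has a neighbor in $S$. For a given $T$ there are at most $\Delta$ such components. The span of their fiber vectors is not contained in $\ker M$, so it meets $\ker M$ in dimension at most $\Delta-1$.

By Lemma \ref{lemIso}, every isotropic plane lies in one of these finitely many subspaces. Lemma \ref{lemTrans} gives $L\subset\ker M$ of dimension $\kappa-\Delta+1$ without isotropic planes. Since $\rho(L)\le N$, Theorem \ref{thmMatrix} gives the inequality. The last claim follows from $n-1\le N\le\Delta n/2$. $\quad\Box$

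\me
We return to the notation of \ref{subsLog}. Let $t_1$ be the maximum of $\dim K_f$ over the fibrations of $X$, or $0$ if there are none.

\begin{prop}\label{propLog}
If $m=t-t_1\ge1$, then $w(U)\ge\rho(K)\ge (m\log^2m)/20$.
\end{prop}
\begin{proof}
Apply Lemma \ref{lemIso} to the matrix (\ref{eqM}) and an isotropic plane $P\subset K$. The fiber vectors $x_\alpha$ do not involve the index $0$. Each spans the kernel of an integer matrix, so we can take them integral. They define $r\geq 3$ connected, pairwise disjoint effective divisors $Z_\alpha$ supported on $D$, with $Z_\alpha\cdot Z_\beta\cdot D_0^{n-2}=0$ for all $\alpha,\beta$. By the Hodge index theorem their classes are proportional. By Theorem \ref{thmTo} they are multiples of fibers of a fibration $f$. The elements of $P$ are combinations of these fibers with zero class, so $P\subset K_f$.

By Lemma \ref{lemTrans}, $K$ has a subspace of dimension $m$ without isotropic planes. The claim follows from Theorem \ref{thmMatrix} and (\ref{eqRes}).
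\end{proof}

\subsection{Forms without poles.} These are square integrable, and no cutoff is needed for them. Let $g_1$ be the maximal genus of the base of a fibration of $X$, or $0$ if there are none.

\begin{lem}\label{lemHol}
If $m=g-g_1\ge2$, then $w(U)\ge m^2/4$.
\end{lem}
\begin{proof}
By Theorem \ref{thmCdF} and Lemma \ref{lemTrans}, there is a subspace $E\subset H^0(X,\Om^1_X)$ of dimension $m$ in which independent forms have nonzero product. This settles $m=2$, so assume $m\ge3$. Let $Y\subset X$ be a smooth surface cut out by very ample divisors, with $Y=X$ if $n=2$. By the Lefschetz theorem, holomorphic $2$-forms restrict injectively to $Y$.

Put $V=E^*$ and fix a volume form $\nu$ on $Y$. At each point $y$, choose a $(2,0)$-covector $\omega_y$ with $\omega_y\wedge\overline{\omega}_y=\nu_y$, measurably in $y$. Write $(a\wedge b)_y=\zeta_y(a,b)\,\omega_y$. The bivectors $\zeta_y\in\Lam^2V$ are decomposable, and they span a space of dimension at most $w(U)$.

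Lemma \ref{lemMin} applies with $p=2$ to
$$
\Phi=\int_Y|\zeta_y|^2\nu,\qquad\Psi(a,b)=\int_Y|\zeta_y(a,b)|^2\nu .
$$
Take a minimizing Hermitian inner product. Let $\mu$ be the image of $|\zeta_y|^2\nu/\Phi$ under $y\mapsto\zeta_y/|\zeta_y|$. The variation of $\Phi$ in the direction $B$ is $\Phi\int\tr(BP_\xi)\,d\mu$, so $\mu$ is balanced.

Let $\eta_a\in H^{1,1}(Y)$ be the real class of $\sqrt{-1}\,a\wedge\overline a$. Then
$$
\eta_a\cdot\eta_b=\Phi\int|\xi(a,b)|^2d\mu,
$$
and in particular $\eta_a^2=0$. Let $\eta=\sum\eta_{e_j}$ for an orthonormal basis $e_j$ of $E$. Since $\sum_j|\xi(a,e_j)|^2=\|a|_\xi\|^2$, we get $\eta\cdot\eta_a=2\Phi/m$ for unit vectors $a$, and $\eta^2=2\Phi>0$. For orthonormal $a,b$, the Hodge index theorem gives
$$
2(\eta_a\cdot\eta_b)\cdot 2\Phi=(\eta_a+\eta_b)^2\,\eta^2\le\big(\eta\cdot(\eta_a+\eta_b)\big)^2=16\Phi^2/m^2 .
$$
So $\int|\xi(a,b)|^2d\mu\le4/m^2$, and we conclude by Lemma \ref{lemRank}.
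\end{proof}

\subsection{Varieties, groups, and plane curves.} It remains to combine the two kinds of forms.

\me\noi{\it Proof of Theorem \ref{thmMain}.} Curves have $s=0$, so $\dim U\ge2$. Let $\varphi(y)=(y\log^2y)/20$. On $[1,\infty)$ this function is increasing and at most $y^2/4$, and $\varphi(1)=0$. We must show $w(U)\ge\varphi(s/3)$. If $t-t_1\ge s/3$, this follows from Proposition \ref{propLog}. If $g-g_1\ge s/3$, it follows from Lemma \ref{lemHol}.

In the remaining case,
$$
g_1+t_1>g+t-2s/3=\gamma(U)+s/3 .
$$
By (\ref{eqGamma}), $g_1$ and $t_1$ are at most $\gamma(U)$. So both exceed $s/3$. Let $f:X\ra B$ and $f^\circ:X\ra B^\circ$ be fibrations that attain $g_1$ and $t_1$, respectively.

Suppose that $(f,f^\circ)$ is not dominant. Since both maps have connected fibers, they then agree up to an isomorphism of the bases. Then (\ref{eqGamma}) gives $g_1+t_1\le\gamma(U)$, a contradiction. Hence $(f,f^\circ)$ is dominant, and pullback embeds
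$$
H^0(B,\Om^1_B)\otimes H^0(B^\circ,\Om^1_{B^\circ}(\log\Sigma_{f^\circ}))
$$
into $H^0(X,\Om^2_X(\log D))$. Therefore $w(U)\ge g_1t_1>(s/3)^2\geq\varphi(s/3)$. $\quad\Box$

\me\noi{\it Proof of Corollary \ref{corGroups}.} Let $G=\pi_1(U)$. The cup product on $H^1(U,\bC)$ has rank at least $w(U)$ and factors through $H^2(G,\bC)$. So $b_2(G)\ge w(U)$.

We claim that $\sigma(G)\le2s(U)$. This is clear if $\gamma(U)=0$. Otherwise, take a pencil $U\ra C$ with $\oq(C)=\gamma(U)$. Over a Zariski open subset of $C$ it is a topological fiber bundle with connected fiber, so $G$ surjects onto $\pi_1(C)$. The map $H^1(C)\ra H^1(U)$ is an injection of mixed Hodge structures, so $t(C)\le t(U)$. Hence
$$
\sigma(G)\le b_1(U)-b_1(C)=2s(U)-\big(t(U)-t(C)\big)\le2s(U).
$$
Theorem \ref{thmMain} now gives the inequality in (a). The number of relations in any presentation is at least $b_2(G)$.

For (b), finite covers of $U$ are quasi-projective, so (a) applies to $G'$. If $G$ has a finite presentation with $R$ relations, then $G'$ has one with $RN$ relations. So either $\sigma(G')<6$, or $\sigma(G')\log^2(\sigma(G')/6)\le120RN$. $\quad\Box$

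\me\noi{\it Proof of Corollary \ref{corCurves}.} Blow up all singular points of $C$, and continue until the total transform $D$ has simple normal crossings. Then $t=k-1$. Every fibration of the resulting surface has base $\bP^1$ and comes from a linear pencil of plane curves without fixed components. So $t_1\le p-1$, and Proposition \ref{propLog} gives $\rho(K)\ge (k-p)\log^2(k-p)/20$.

For $a,b\in K$ and every $i$, we have $\sum_jM_{ij}(a_ib_j-a_jb_i)=0$. Thus the numbers $M_{ij}(a_ib_j-a_jb_i)$ form a $1$-cycle on the graph of $M$, which avoids the vertex $0$. So $\rho(K)$ is at most the first Betti number of the dual graph of $D$. Contract the tree of exceptional curves over each singular point. This leaves a connected graph with one vertex for each component and each singular point of $C$, and one edge for each branch at a singular point. Its first Betti number is $\sum_x(r_x-1)-k+1$. $\quad\Box$

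\section{Remarks on sharpness}

\subsection{The linear bound.} The absence of isotropic planes alone gives nothing beyond $2s-3$. Indeed, on polynomials of degree less than $s$ in one variable, the map $a\wedge b\mapsto ab'-ba'$ has rank $2s-3$ and vanishes on no nonzero decomposable element. The additional input in Theorem \ref{thmMain} is the Hodge index theorem. We have not optimized the constants, and our bound exceeds $2s-3$ only when $s$ is of order $10^5$ or larger.

\subsection{Possible improvements.} If $U=C\times C$ for a curve with $\oq(C)=h\geq 2$, then $s(U)=h$ and $w(U)=h^2$. So the optimal order in Theorem \ref{thmMain} lies between $s\log^2s$ and $s^2$.

\begin{que}\label{queQuad}
Is there a constant $c>0$ such that $w(U)\ge c\,s(U)^2$ for every smooth complex quasi-projective variety $U$ with $s(U)\ge2$?
\end{que}

A positive answer cannot come from Theorem \ref{thmMatrix}, as the next example shows.

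\begin{ex}
Let $B$ be the incidence matrix of a finite projective plane of order $h$. Then $BB^t=hI+J$, where $J$ is the all-ones matrix. Put
$$
M=\begin{pmatrix}-hI&B\\ B^t&-I\end{pmatrix}.
$$
For the plane over a finite field, this is the intersection matrix of the lines and the exceptional curves after all rational points are blown up. The Schur complement of $-I$ is $J$. So $M$ is admissible and $\dim\ker M=h^2+h$. Its graph has degree $h+1$. As in the proof of Corollary \ref{corGraphs}, the kernel has a subspace $L$ of dimension $m=h^2$ without isotropic planes. However,
$$
\rho(L)\le(h+1)(h^2+h+1)=O(m^{3/2}).
$$
\end{ex}

\end{document}
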